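# Vojta's conjecture implies the Batyrev–Manin and Malle upper bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider Vojta's conjecture in the special case of rational points on rational varieties over $\mathbb Q$, with empty divisor. We prove that this case is equivalent to Vojta's general $abc$ conjecture, with truncated counting functions, for algebraic points of bounded degree on all varieties. It is also equivalent to a strong form of the Batyrev–Manin upper bound for all smooth projective varieties over number fields. It implies the upper bound in Malle's conjecture for every group, and the $\ell$-torsion conjecture for class groups. The case of rational surfaces already implies the full $abc$ conjecture.

## 1. Introduction

Logarithmic heights $h_L$ are absolute. For points over a fixed number field $k$ we put $H_L=\exp([k:\mathbb Q]h_L)$. For an algebraic point $x$ with residue field $F$, and an effective divisor $D$ not containing $x$, put
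$$d(x)=\frac{\log|\operatorname{disc}F|}{[F:\mathbb Q]},\qquad N^{(1)}(D,x)=\frac1{[F:\mathbb Q]}\sum_{x\text{ meets }D\bmod\mathfrak p}\log N\mathfrak p .$$
A statement holds for *general* points if it holds outside a proper Zariski closed subset. This subset, and all implied constants, may depend on all the fixed data. Throughout, $A$ is an ample divisor and $\varepsilon>0$ is arbitrary.

### Results

**Theorem A.** *The following statements are equivalent.*

* **(V0)** *For every smooth projective variety $Y$ birational over $\mathbb Q$ to a projective space, general $y\in Y(\mathbb Q)$ satisfy*
$$h_{K_Y}(y)\le\varepsilon h_A(y)+O(1).$$
* **(V1)** *(Vojta's Main Conjecture.) For every smooth projective $X$ over a number field $k$, normal crossings divisor $D$ and finite set of places $S$, general $x\in X(k)$ satisfy*
$$m_S(D,x)+h_{K_X}(x)\le\varepsilon h_A(x)+O(1).$$
* **(V2)** *(Vojta's general $abc$ conjecture.) For all such $X,D$ and every $r$, general algebraic points of degree at most $r$ satisfy*
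$$h_{K_X+D}(x)\le N^{(1)}(D,x)+d(x)+\varepsilon h_A(x)+O(1).$$
* **(F)** *For every smooth projective $Y$ over $\mathbb Q$ and general $y\in Y(\mathbb Q)$, the tangent space $T_yY$ is spanned by integral vectors of norm $\ll H_A(y)^\varepsilon$.*
* **(BM)** *For every smooth projective $X$ over a number field $k$, and every $\mathbb Q$-divisor $L$ with $K_X+L$ big, there is a dense open $U\subset X$ such that*
$$\sum_{x\in U(k)}H_L(x)^{-1}<\infty .$$

The counting statement comes from a more general principle: up to a factor $B^\varepsilon$, a system of equations has no more solutions in a box of size $B$ than its linearizations have.

Let $V\subset\mathbb A^N_{\mathbb Q}$ be a closed subscheme. For a vector of algebraic numbers, let $\|\cdot\|$ be the largest absolute value of a conjugate of a coordinate. For $\alpha\in V(\overline{\mathbb Q})$ and $F=\mathbb Q(\alpha)$, put
$$L_\alpha=T_\alpha V\cap\mathcal O_F^N,\qquad n_\alpha(B)=\#\{\xi\in L_\alpha:\|\xi\|\le B\}.$$

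**Theorem B.** *Assume (V0). Let $B\ge2$, and let $R\le B$ be a positive integer. Let $\Sigma$ be a nonempty set of points $\alpha\in V(\overline{\mathbb Q})$ of degree $r$, with algebraic integer coordinates, such that $\|\alpha\|\le B$ and $\mathbb Q(\alpha)$ is unramified at every prime not dividing $R$. Then*
$$\#\Sigma\ll_{V,r,\varepsilon}B^\varepsilon\max_{\alpha\in\Sigma}n_\alpha(B).$$

Write $N(U,L,B)=\#\{x\in U(k):H_L(x)\le B\}$ and $a(X,L)=\inf\{t:K_X+tL\text{ is big}\}$.

**Corollary C.** *Assume (V0). Let $X$ be smooth and projective of positive dimension over $k$.*

1. *For $L$ ample and $\varepsilon>0$, there is a dense open $U$ with $N(U,L,B)\ll B^{a(X,L)+\varepsilon}$.*
2. *If $X$ is Fano, a single dense open $U$ satisfies $N(U,-K_X,B)\ll_\varepsilon B^{1+\varepsilon}$ for all $\varepsilon>0$.*

**Corollary D.** *Assume (V0), and fix $r\ge2$.*

1. *There are $\ll_{r,\varepsilon}D^\varepsilon$ number fields of degree $r$ and discriminant $\pm D$.*
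2. *Let $G\subset S_r$ be transitive, and let $\iota=\min_{1\ne g\in G}(r-\#\{\text{orbits of }g\})$. A number field $k$ has $\ll B^{1/\iota+\varepsilon}$ extensions of degree $r$ with Galois group $G$ and discriminant of norm at most $B$.*
3. *For every prime $\ell$, all fields $F$ of degree $r$ satisfy $\#\mathrm{Cl}(F)[\ell]\ll_{r,\ell,\varepsilon}|\operatorname{disc}F|^\varepsilon$.*

**Theorem E.** *Statement (V0) for rational surfaces implies the $abc$ conjecture over $\mathbb Q$.*

### Previous results

Vojta [Vo98] deduced (V2) from his conjecture for algebraic points with a discriminant term. Starting from the Main Conjecture [Vo87], which concerns only rational points, he deduced $abc$ using varieties of unbounded dimension [Vo00]. He also obtained a weak form of $abc$ from one threefold with $D=0$. Yasufuku [Ya] showed that the Main Conjecture on certain rational surfaces, with $D\neq0$, implies the case of $abc$ in which two of the three terms are $S$-units. To my knowledge, (V1) was not known to imply (V2).

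McKinnon [Mc] deduced the Batyrev–Manin bound [BM] from the Main Conjecture for surfaces of nonnegative Kodaira dimension, in particular for K3 surfaces. His argument extends to higher dimension under a uniruledness hypothesis, but it requires nonnegative Kodaira dimension. Corollary C has no such restriction and includes all Fano varieties.

The three parts of Corollary D are the discriminant multiplicity conjecture, the upper bound in Malle's conjecture [Ma], and the $\ell$-torsion conjecture. The deductions of parts 2 and 3 from part 1 are known; see [Du, PTW]. For comparison, Lemke Oliver and Thorne [LT] bound the number of degree $r$ fields of discriminant at most $B$ by $O(B^{c(\log r)^2})$. Under GRH, Ellenberg and Venkatesh [EV] bound $\ell$-torsion with exponent $\frac12-\frac1{2\ell(r-1)}+\varepsilon$. Heuristic and conjectural links between the conjectures of Manin and Malle appear in [Yd, ESZ].

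We do not prove (V0). Theorems A and E are unconditional, while B, C and D assume (V0). On 7 December 2026 Alpöge announced a proof of Vojta's conjecture, with statements but no proofs released; see [Tu, §1.4]. Nothing here relies on that announcement. Any proof of the Main Conjecture would make all the statements above unconditional.

### Method

In §3 we obtain truncated counting functions from one auxiliary variable with prescribed valuations. This develops ideas of [Ya] and [Vo00].

In §4 we regard a limit of heights as a movable curve class, as in McQuillan's work and in the Ben Yaacov–Hrushovski theory of globally valued fields. The algebraicity theorem of Campana and Păun then turns a bound for determinants into a bound in every tangent direction. This gives (F), which concerns the slopes studied by Peyre [Pe].

In §5 we show that short tangent vectors on a suitable blow-up behave like derivations of a function field; compare [Pa]. These derivations give (V2) in §6. In §7 we apply them to many congruent points at once. That step draws on McKinnon's repulsion principle [Mc] and on the use of congruence classes in the determinant method [HB].

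## 2. Conventions

Varieties are integral. A variety over a number field may be regarded as a variety over $\mathbb Q$.

**Local heights.** Let $D$ be an effective Cartier divisor on a projective variety $Y$, and fix a projective model over $\mathbb Z$. For $y\in Y(\mathbb Q)\setminus D$, put $\lambda_{D,p}(y)=n_p\log p$, where $n_p$ is the intersection multiplicity with the closure of $D$. Choose a Weil function $\lambda_{D,\infty}\ge0$, and take $h_D=\sum_v\lambda_{D,v}$.

Local heights respect sums, inequalities and pullbacks, and they turn scheme-theoretic intersections into minima [Si]. These relations are exact outside a finite set $S$ of places, and hold up to $O(1)$ in $S$. We assume $\infty\in S$, and enlarge $S$ freely in terms of the fixed geometric data.

Vector bundles carry norms $\|\cdot\|_v$ that are continuous at infinity and come from a model at finite places. Absolute values extend the usual ones on $\mathbb Q$. The integral vectors in the fibre at a rational point form a lattice. Statement (F) does not depend on these choices.

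**Generic sequences.** A sequence of points is *generic* if every proper closed subset contains only finitely many of its terms. We use the following standard facts.

* There are countably many subvarieties. So if a property does not hold for general points, it fails along a generic sequence.
* Every sequence has a subsequence that is generic in a closed subvariety. Take a minimal closed set containing infinitely many terms.
* A variety with a generic sequence of rational points is geometrically integral.
* Along a generic sequence, images under a rational map have height $O(h_A+1)$.

**Lemma 2.1.** *Let $g:W\dashrightarrow V_0$ be a dominant rational map of projective varieties over $\mathbb Q$. There are birational morphisms $W'\to W$ and $V\to V_0$ of projective varieties, with $W'$ normal and $V$ smooth, and a simple normal crossings divisor $\Delta\subset V$, with the following property. The induced map $g':W'\to V$ is an equidimensional morphism, and it is smooth at the generic points of all fibres over $V\setminus\Delta$.*

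*Proof.* Flatten the graph of $g$ by blowing up $V_0$ [RG, 5.2.2]. In characteristic zero, the fibres of the resulting flat family are geometrically reduced over a dense open set. Take a log resolution $V$ of the base and of the complement of that open set. Pull back the family and normalize. ∎

## 3. Truncation from one auxiliary variable

Let $X$ be smooth and projective over $\mathbb Q$, and let $D$ be an effective divisor on $X$. Let $\Theta$ be a reduced divisor on $\mathbb P^1$, and let $M\ge1$ be an integer. We use the letters $D,\Theta$ for their pullbacks too.

Let $X_M\to X\times\mathbb P^1$ be a birational morphism from a smooth projective variety on which the ideal $\mathcal I_D+\mathcal I_\Theta^M$ becomes $\mathcal O(-C)$ for a divisor $C$. For every prime divisor $E\subset X_M$ and every place $v$,
$$\operatorname{ord}_EC=\min(\operatorname{ord}_ED,\,M\operatorname{ord}_E\Theta),\qquad \lambda_{C,v}(x,t)=\min(\lambda_{D,v}(x),\,M\lambda_{\Theta,v}(t)).\tag{3.1}$$
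If $\lambda_{D,p}(x)=n_p\log p$, put $R(x)=\prod_pp^{\lceil n_p/M\rceil}$. Then
$$\log R(x)\le h_D(x),\qquad \log R(x)\le N^{(1)}(D,x)+h_D(x)/M.\tag{3.2}$$

We need many points $t$ that meet $\Theta$ modulo $R(x)$ and have height close to $R(x)^{1/2}$. Let $\ell_1,\dots,\ell_M$ be the first $M$ primes, and put
$$G(U,V)=UV\prod_{1<\delta\mid\ell_1\cdots\ell_M}(U^2-\delta V^2).$$

**Lemma 3.1.** *Let $\tau\ge1$. Let $R\le\tau^M$ be a positive integer whose $\ell_j$-part is at most $\tau$ for each $j$. For every $n_0$ there are $n_0$ distinct fractions $t=u/v$ in lowest terms with*
$$R\mid G(u,v),\qquad |t|\le1/\tau,\qquad \max(|u|,|v|)\ll_{M,n_0}R^{1/2}\tau^4 .$$

*Proof.* For a lattice $\Lambda\subset\mathbb Z^2$ with shortest vector $w$, put $\sigma(\Lambda)=\det\Lambda/|w|^2$. Minkowski's theorem gives $\sigma\ge1/2$. We first construct a lattice on which $R\mid G$, such that $\mathbb Z^2/\Lambda$ is cyclic of order $R$ and $\sigma(\Lambda)\ll\tau$.

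Let $R_0$ be the product of the prime powers $q\,\|\,R$ with $q>\tau$. There are fewer than $M$ of them, and they are coprime to $\ell_1\cdots\ell_M$. By linear algebra over $\mathbb F_2$ and Hensel's lemma, some divisor $\delta>1$ of $\ell_1\cdots\ell_M$ is a square modulo $R_0$, say $\delta\equiv\beta^2$. Start with the lattice $u\equiv\beta v\pmod{R_0}$. On its nonzero vectors, $u^2-\delta v^2$ is a nonzero multiple of $R_0$. Hence $\sigma\le\delta$.

Now treat the remaining prime powers $q=p^a\le\tau$ of $R$ one at a time. The current lattice $\Lambda$ has index prime to $p$, so its shortest vector $w$ has a coordinate that is nonzero modulo $p$. Let $\Lambda'\subset\Lambda$ be the sublattice on which that coordinate is divisible by $q$. It has index $q$. Nonzero vectors of $\Lambda'$ parallel to $w$ have length at least $q|w|$, and the others have length at least $\det\Lambda/|w|$. Therefore
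$$\sigma(\Lambda')\le\max\big(\sigma(\Lambda)/q,\ q/\sigma(\Lambda)\big)\le\max(\sigma(\Lambda),2\tau).$$
The final lattice $\Lambda$ has the required properties. It has a basis $w_1,w_2$ of lengths at most some $\rho\ll(R\tau)^{1/2}$. Since $\mathbb Z^2/\Lambda$ is cyclic, $w_1$ and $w_2$ do not both vanish modulo any prime.

Let $\omega$ be the number of prime factors of $R$, and put $J=(n_0+1)4^\omega$. Then $J\ll R^{1/M}\le\tau$. If at most one residue class is excluded modulo each $p\mid R$, inclusion–exclusion leaves at least $J2^{-\omega}-2^\omega\ge n_0$ integers in $[1,J]$. So there is $j\le J$ for which $w_3=w_1+jw_2$ is nonzero modulo every $p\mid R$.

Choose $w_0\in\Lambda$, not parallel to $w_3$, within distance $2\rho$ of the point $(0,8J^2\rho\tau)$. The vectors $w_0+jw_3$ with $1\le j\le J$ are pairwise nonparallel and lie within $4J^2\rho$ of that point. At least $n_0$ of them are nonzero modulo every $p\mid R$. Divide each of these by the gcd of its coordinates, which is prime to $R$. This gives the required fractions. ∎

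**Proposition 3.2.** *Suppose that $D$ has normal crossings, and that the inequality in (V0) holds on all smooth projective varieties birational to $X\times\mathbb P^1$. Then general $x\in X(\mathbb Q)$ satisfy*
$$h_{K_X+D}(x)\le N^{(1)}(D,x)+\varepsilon h_A(x)+O(1).$$

*Proof.* Take $\Theta=\{G=0\}$. We claim that $K_{X_M/X\times\mathbb P^1}\ge C$. Let $a_E\ge0$ be the coefficient of a prime divisor $E$ in this relative canonical divisor. If $\operatorname{ord}_E\Theta=0$, then $\operatorname{ord}_EC=0$. Otherwise, since $D+\Theta$ has normal crossings and hence is log canonical,
$$a_E\ge\operatorname{ord}_ED+\operatorname{ord}_E\Theta-1\ge\operatorname{ord}_EC.$$
This proves the claim. The hypothesis on $X_M$ now gives
$$h_{K_X}(x)-2h(t)+h_C(x,t)\le\frac{h_A(x)+h(t)}M+O(1)\tag{3.3}$$
outside a proper closed subset of $X\times\mathbb P^1$, which we take to contain $D+\Theta$. For some fixed $n_0$ and general $x$, the fibre of this subset over $x$ has fewer than $n_0$ points.

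Apply Lemma 3.1 with $R=R(x)$ and $\tau=\ell_M\exp(h_D(x)/M)$, and choose $t$ outside that fibre. Then $M\lambda_{\Theta,v}(t)\ge\lambda_{D,v}(x)$ at every place, up to $O(1)$ in $S$. So $h_C(x,t)\ge h_D(x)-O(1)$ by (3.1). By (3.2),
$$2h(t)\le N^{(1)}(D,x)+9h_D(x)/M+O(1),\qquad h(t)\le5h_D(x)+O(1).$$
Substituting in (3.3) gives
$$h_{K_X+D}(x)\le N^{(1)}(D,x)+\frac{14h_D(x)+h_A(x)}M+O(1).$$
Take $M$ large. ∎

The case $X=\mathbb P^1$, $D=[0]+[1]+[\infty]$ is **Theorem E**.

## 4. Short tangent vectors: (V0) implies (F)

Let $W$ be a complex projective manifold. A class $\gamma\in N_1(W)_{\mathbb R}$ is *movable* if it is nonnegative on effective divisors. We use the following facts about slopes with respect to such a class.

* Harder–Narasimhan filtrations exist, and $\mu_{\min}$ is additive under reflexive tensor products ([GKP]; see [CP, §2]).
* A foliation $\mathcal F\subset T_W$ with $\mu_{\min}(\mathcal F)>0$ has algebraic leaves [CP, Theorem 1.1].

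**Proposition 4.1.** *Assume (V0). Let $W$ be smooth and projective over $\mathbb Q$, and let $\mathcal L\subset\Omega^1_W$ be an invertible subsheaf. Then $h_{\mathcal L}(w)\le\varepsilon h_A(w)$ for general $w\in W(\mathbb Q)$.*

*Proof.* Suppose that the inequality fails along a generic sequence $w_i$. By Northcott's theorem, $h_A(w_i)\to\infty$. Numerically trivial bundles have height $o(h_A)$. So, after passing to a subsequence,
$$\gamma\cdot L=\lim_i h_L(w_i)/h_A(w_i)$$
defines a linear form on $N^1(W)_{\mathbb R}$. It is nonnegative on effective divisors. Averaging over Galois conjugates extends it to a Galois-invariant movable class on $W_{\mathbb C}$.

Since $\gamma\cdot\mathcal L>0$, we have $\mu_{\min}(T_W)<0$. Let $\mathcal F\subset T_W$ be the part of the Harder–Narasimhan filtration with strictly positive slopes; it may be zero. All slopes of $T_W/\mathcal F$ are nonpositive, and the last is negative. Thus, with $q=\operatorname{rank}(T_W/\mathcal F)$, the invertible sheaf
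$$\mathcal N=\det(T_W/\mathcal F)^{-1}\subset\Omega_W^q$$
satisfies $\gamma\cdot\mathcal N>0$.

The Lie bracket map $\bigwedge^2\mathcal F\to T_W/\mathcal F$ vanishes by comparison of slopes. So $\mathcal F$ is a foliation with algebraic leaves. By uniqueness it is defined over $\mathbb Q$. A transcendence basis of its field of rational first integrals gives a dominant map $g:W\dashrightarrow\mathbb P^q$ over $\mathbb Q$, with $\mathcal F=\ker dg$ generically.

Apply Lemma 2.1 to obtain $\beta:W'\to W$, $g':W'\to V$ and $\Delta$. The sheaves $\beta^*\mathcal N$ and $g'^*\omega_V(\Delta)$ span the same line of rational $q$-forms. Comparing them defines a Cartier divisor $\Gamma$ with
$$\mathcal O(\Gamma)=g'^*\omega_V(\Delta)\otimes\beta^*\mathcal N^{-1}.$$

*We claim that $\Gamma$ is effective and that its support contains $g'^{-1}(\Delta)$.* Let $E$ be a prime divisor of $W'$. At its generic point, write a generator of $\beta^*\mathcal N$ as $\varphi\, g'^*\eta$, where $\eta$ generates $\omega_V(\Delta)$. This $q$-form is regular along $E$, and $\operatorname{ord}_E\Gamma=\operatorname{ord}_E\varphi$.

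If $g'(E)\not\subset\Delta$, then $g'$ is smooth at the generic point of $E$. This follows from generic smoothness when $E$ is horizontal, and from Lemma 2.1 otherwise. So $g'^*\eta$ does not vanish along $E$, and $\operatorname{ord}_E\varphi\ge0$.

If $g'(E)\subset\Delta$, equidimensionality shows that $E$ dominates a component of $\Delta$. Locally we may take $\eta=\frac{dv_1}{v_1}\wedge dv_2\wedge\dots\wedge dv_q$. Its pullback has residue $(\operatorname{ord}_Ev_1)\,dv_2\wedge\dots\wedge dv_q\ne0$ on $E$. So $\operatorname{ord}_E\varphi\ge1$. This proves the claim.

It follows that $N^{(1)}(\Delta,g'(w_i))\le h_\Gamma(w_i)+O(1)$. Hence
$$h_{\mathcal N}(w_i)\le h_{K_V+\Delta}(g'(w_i))-N^{(1)}(\Delta,g'(w_i))+O(1).$$
The variety $V$ is rational and the sequence $g'(w_i)$ is generic. By Proposition 3.2, the right side is at most $o(h_A(w_i))$. This contradicts $\gamma\cdot\mathcal N>0$. ∎

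**Proof that (V0) implies (F).** Suppose that (F) fails for $Y$ and $\varepsilon$. By Mahler's transference theorem, there are a generic sequence $y_i$ and primitive vectors $\eta_i$ in the cotangent lattices at $y_i$ with $\|\eta_i\|_\infty\ll H_A(y_i)^{-\varepsilon}$.

Let $P\to Y$ be the bundle of lines in $\Omega^1_Y$, with tautological subbundle $\mathcal L$. The points $w_i=(y_i,[\eta_i])$ satisfy
$$h_{\mathcal L}(w_i)=-\log\|\eta_i\|_\infty+O(1)\ge\varepsilon h_A(y_i)-O(1).$$
Since $\mathcal L^{-1}\otimes\mathcal O(cA)$ is ample for large $c$, their ample heights are $O(h_A(y_i))$.

Pass to a subsequence that is generic in a subvariety of $P$, and let $W$ be a resolution of that subvariety. The map $W\to Y$ is dominant, so the composite $\mathcal L|_W\to\Omega_Y^1|_W\to\Omega^1_W$ is injective. This contradicts Proposition 4.1. ∎

## 5. Arithmetic derivations

Let $Y$ be a quasi-projective variety over $\mathbb Q$. A *test map* consists of a finite étale cover $Z\to Y^\circ$ of a smooth dense open subset of $Y$, together with a morphism $f:Z\to X\setminus D$. Here $X$ is smooth and projective, and $D$ has normal crossings.

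Let $z$ be a closed point above $y\in Y^\circ(\mathbb Q)$, with residue field $F$. A vector $\xi\in T_yY$ lifts uniquely to $T_zZ$. We measure $df(\xi)$ using fixed norms on $T_X(-\log D)$. For a prime $\mathfrak p\mid p$ of $F$, let $e_{\mathfrak p}$ be its ramification index over $\mathbb Q$. Put $\chi_{\mathfrak p}=1$ if $f(z)$ meets $D$ modulo $\mathfrak p$, and $\chi_{\mathfrak p}=0$ otherwise.

**Proposition 5.1.** *Assume (F). Let $y_i\in Y(\mathbb Q)$ be a generic sequence, and let $B_i\to\infty$ with $h(y_i)=O(\log B_i)$. Fix $\varepsilon>0$ and finitely many test maps. For all large $i$ there is a finite set $\Xi$ spanning $T_{y_i}Y$, generating a group $\Lambda$, and for each prime $p$ there is a subgroup $\Lambda_p\subset\Lambda$ of index $1$ or $p$, with the following properties. For every test map and every $z$ above $y_i$:*

* **(a)** *$\|df(\xi)\|_v\le B_i^\varepsilon$ for $\xi\in\Xi$ and $v\mid\infty$;*
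* **(b)** *$\|df(\xi)\|_{\mathfrak p}\le1$ for $\xi\in\Lambda_p$ and $\mathfrak p\mid p$;*
* **(c)** *$\|df(\xi)\|_{\mathfrak p}\le p^{(e_{\mathfrak p}-1+\chi_{\mathfrak p})/e_{\mathfrak p}}$ for $\xi\in\Lambda$ and $\mathfrak p\mid p$.*

*Proof.* Write $y=y_i$ and $B=B_i$. We may assume that each $Z$ is irreducible.

*Step 1: models.* By Lemma 2.1, we may replace $Y$ by a smooth projective model whose normalization in each $\mathbb Q(Z)$ maps to the corresponding $X$. Choose an effective divisor $\Delta\subset Y$ whose complement lies in every $Y^\circ$. Choose $M$ so that $2h_\Delta(y)/M\le\frac\varepsilon3\log B$ for all large $i$.

Apply the construction of §3 to $(Y,\Delta)$, now with $\Theta=[0]$. We obtain $Y'\to Y\times\mathbb P^1$ and a divisor $C$. We may assume that the reduced preimage $\Delta'$ of $\Delta$ has simple normal crossings. By (3.1), a component of $\Delta'$ that is not in $\Theta$ does not occur in $C$. Therefore
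$$\Delta'\le\Theta+(\Delta-C).\tag{5.1}$$

Let $\pi:Z'\to Y'$ be the normalization in $\mathbb Q(Z\times\mathbb P^1)$. It is étale outside $\Delta'$. The map $f$ gives a morphism $f':Z'\to X$ with $f'^{-1}(D)\subset\pi^{-1}(\Delta')$. In codimension one, $\pi^*\Omega^1_{Y'}(\log\Delta')$ is the sheaf of forms on $Z'$ with logarithmic poles along $\pi^{-1}(\Delta')$. Since $Z'$ is normal, the differential is a morphism of vector bundles
$$\pi^*T_{Y'}(-\log\Delta')\longrightarrow f'^*T_X(-\log D).\tag{5.2}$$
Its norm is bounded at every place, and is at most $1$ outside $S$.

*Step 2: an almost transversal lift.* Write $\lambda_{\Delta,p}(y)=n_p\log p$, and put $R=\prod_p p^{\lceil n_p/M\rceil}$. Take
$$t=\frac R{1+jR},$$
where $j$ is a positive integer with $j=\exp(\lambda_{\Delta,\infty}(y)/M)+O(1)$. Then
$$\lambda_{\Theta,p}(t)=\lceil n_p/M\rceil\log p,\qquad \lambda_{\Theta,\infty}(t)=\lambda_{\Delta,\infty}(y)/M+O(1),\qquad h(t)=O(\log B).$$
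By varying $j$ in an interval of bounded length, we can make $y'=(y,t)$ avoid any fixed proper closed subset, for large $i$. So by (F) we may assume that $T_{y'}Y'$ has a basis of integral vectors of norm $\ll B^{\varepsilon/3}$.

By (3.1), the local heights of $\Delta-C$ at $y'$ vanish, up to $O(1)$ in $S$. Thus (5.1) gives $\lambda_{\Delta',v}(y')\le\lambda_{\Theta,v}(t)$, again up to $O(1)$ in $S$.

Call a place *bad* if it lies in $S$, or if it is a prime with $\lambda_{\Delta',p}(y')\ge2\log p$. At a bad prime outside $S$ we have $\lceil n_p/M\rceil\ge2$, and hence $\lceil n_p/M\rceil\le2n_p/M$. Consequently
$$\sum_{v\text{ bad}}\lambda_{\Delta',v}(y')\le2h_\Delta(y)/M+O(1)\le\tfrac\varepsilon3\log B+O(1).\tag{5.3}$$
At every other prime, $y'$ either misses $\Delta'$ or meets it with multiplicity one at a smooth point. In the second case, call $p$ *transversal*.

*Step 3: the vectors.* A local equation of $\Delta'$ multiplies $T_{Y'}$ into $T_{Y'}(-\log\Delta')$. Multiply our basis by the integer
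$$N_0\prod_{p\text{ bad}}\exp\lambda_{\Delta',p}(y'),$$
where the fixed integer $N_0$ absorbs the bounded errors at primes in $S$, including those in (5.2). Call the resulting set $\Xi'$, and let $\Lambda'$ be the group it generates.

These vectors are integral in $T_{Y'}(-\log\Delta')$ at every nontransversal prime. By (5.3), their archimedean norms in that bundle are $\ll B^{2\varepsilon/3}$. For transversal $p$, let $\Lambda'_p$ consist of the vectors in $\Lambda'$ tangent to $\Delta'$ modulo $p$. It has index $1$ or $p$, and its elements are $p$-integral in $T_{Y'}(-\log\Delta')$. For other $p$, put $\Lambda_p'=\Lambda'$.

Let $\Xi,\Lambda,\Lambda_p$ be the images in $T_yY$. Then (5.2) gives (a) and (b). It also gives (c) at nontransversal primes. When $\chi_{\mathfrak p}=1$, (c) follows from (b), because $p\Lambda\subset\Lambda_p$.

It remains to prove (c) when $p$ is transversal and $\chi_{\mathfrak p}=0$. By Abhyankar's lemma, $Z'$ is smooth above the smooth locus of $\Delta'$. There, a local equation of $\Delta'$ pulls back to a unit times $u^a$, for some local function $u$ and some $a\ge1$, and the Jacobian of $\pi$ is a unit times $u^{a-1}$. These properties spread out to the models outside $S$.

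At $z'=(z,t)$, transversality gives $|u(z')|_{\mathfrak p}^a=1/p$. Since $u(z')$ is a nonunit of $\mathcal O_{F,\mathfrak p}$, we have $|u(z')|_{\mathfrak p}\le p^{-1/e_{\mathfrak p}}$. By Cramer's rule, an integral tangent vector at $y'$ lifts to a vector of $T_{z'}Z'$ of norm at most
$$|u(z')|_{\mathfrak p}^{1-a}=p\,|u(z')|_{\mathfrak p}\le p^{1-1/e_{\mathfrak p}}.$$
The same bound holds for its image in $T_X$. Since $\chi_{\mathfrak p}=0$, the norms on $T_X$ and $T_X(-\log D)$ agree at this point. ∎

We will often test a function $\varphi$, and we write $\xi\varphi=d\varphi(\xi)$. For the target $(\mathbb P^1,[\infty])$ we use the norm $|\xi\varphi|_v/\max(1,|\varphi|_v)$. For the target $(\mathbb P^1,[0]+[\infty])$ we use $|\xi\varphi/\varphi|_v$.

## 6. Algebraic points: (F) implies (V2)

Regard $X$ as a variety over $\mathbb Q$, of dimension $n\ge1$. Suppose that (V2) fails. Then there are $\delta>0$ and a generic sequence of closed points $x_i\notin D$, of one degree $r$ over $\mathbb Q$, with
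$$h_{K_X+D}(x_i)\ge N^{(1)}(D,x_i)+d(x_i)+\delta h_A(x_i).\tag{6.1}$$

The conjugates of $x_i$ define a rational point $y_i$ of $\operatorname{Sym}^rX$, of height $O(h_A(x_i))$. Pass to a subsequence that is generic in a subvariety $Y$. Over a smooth dense open $Y^\circ$, the universal cycle is a finite étale cover $Z\to Y^\circ$ with a map $f:Z\to X\setminus D$.

The fibre over $y_i$ is a single point $z_i$, with residue field $F=\mathbb Q(x_i)$. So $Z$ is irreducible and $(z_i)$ is generic. The map $f$ is dominant, and hence smooth at $z_i$ for large $i$.

Apply Proposition 5.1 with $\log B_i=h_A(x_i)$. Choose $\xi_1,\dots,\xi_n\in\Xi$ such that
$$w=df(\xi_1)\wedge\dots\wedge df(\xi_n)$$
is nonzero. It lies in the fibre of $\mathcal O(-K_X-D)$ at $x_i$.

The group $\Lambda/\Lambda_p$ is cyclic. So $w$ is an integer combination of wedge products in which all factors but at most one come from $\Lambda_p$. By (b) and (c),
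$$\|w\|_{\mathfrak p}\le p^{(e_{\mathfrak p}-1+\chi_{\mathfrak p})/e_{\mathfrak p}}.$$
Together with (a), this gives
$$\begin{aligned}h_{K_X+D}(x_i)&=\frac1r\sum_v[F_v:\mathbb Q_v]\log\|w\|_v+O(1)\\&\le n\varepsilon h_A(x_i)+\frac1r\sum_{\mathfrak p}(e_{\mathfrak p}-1+\chi_{\mathfrak p})\log N\mathfrak p+O(1).\end{aligned}$$
The different of $F$ is divisible by $\prod\mathfrak p^{e_{\mathfrak p}-1}$, so the middle term is at most $d(x_i)+N^{(1)}(D,x_i)$. For $n\varepsilon<\delta$ this contradicts (6.1). ∎

## 7. Counting: proof of Theorem B

We use only (F). For $\alpha\in\Sigma$, let $y(\alpha)\in\mathbb Z^{N'}$ be the coefficient vector of the Chow form
$$P_\alpha(U_0,U)=\prod_{\sigma:\mathbb Q(\alpha)\to\overline{\mathbb Q}}(U_0+U\cdot\sigma\alpha).$$
It has size $O(B^r)$ and determines $\alpha$ up to conjugacy.

In characteristic zero, Chow forms embed $\operatorname{Sym}^r\mathbb A^N$ in $\mathbb A^{N'}$. The universal cycle is finite étale over the locus of reduced cycles. So a rational tangent vector $\xi$ at $y(\alpha)$ gives a vector $\xi\alpha\in\mathbb Q(\alpha)^N$, and $\xi\alpha$ determines $\xi$. Differentiating the Chow form and setting $U_0=-U\cdot\alpha$ gives
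$$(U\cdot\xi\alpha)\prod_{\sigma\ne\mathrm{id}}U\cdot(\sigma\alpha-\alpha)=(\xi P_\alpha)(-U\cdot\alpha,U).\tag{7.1}$$

Call a prime $p$ *good* for $\alpha$ if the conjugates of $\alpha$ remain distinct modulo every prime above $p$. For good $p$, (7.1) and Gauss's lemma show that
$$\xi y\equiv0\pmod p\ \Longrightarrow\ \xi\alpha\equiv0\pmod p.\tag{7.2}$$
For some integer vector $U$ of bounded size, $U\cdot\alpha$ has degree $r$. Every prime that is not good divides its discriminant, which is a nonzero integer of size $O(B^{r(r-1)})$.

The key step bounds the number of ways in which one congruence class can split modulo a further prime.

**Lemma 7.1.** *Fix $0<\eta<1$ and an integer $\kappa\ge0$. The following holds for $B$ large in terms of $V,r,\eta,\kappa$. Let $\Sigma$ and $R$ be as in Theorem B, and let $Q\le B^{r+3}$ be squarefree. Suppose that:*

* *every prime factor of $Q$ is good for every $\alpha\in\Sigma$;*
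* *the vectors $y(\alpha)$ are all congruent modulo $Q$;*
* *for each $\alpha\in\Sigma$, the vectors of $L_\alpha$ of norm at most $B^{1+\eta}/Q$ span a $\mathbb Q$-space of dimension at most $\kappa$.*

*Then, for every prime $q\ge B^\eta$, the set $y(\Sigma)$ meets at most $q^{\kappa+\eta}$ classes modulo $q$.*

*Proof.* Fix integers $b$ and $m$ with
$$b\eta/2>(r+1)N'+r+4,\qquad m>b/\eta .$$
Suppose that there is a sequence of counterexamples with $B\to\infty$.

*A large subvariety.* The $m$-tuples from $y(\Sigma)$ occupy more than $q^{(\kappa+\eta)m}$ classes modulo $q$. The integer points of a fixed $s$-dimensional subvariety of $\mathbb A^{mN'}_{\mathbb Q}$ occupy $O(q^s)$ classes. There are countably many subvarieties, and $q\to\infty$. So we can choose $\alpha_1,\dots,\alpha_m$ in each counterexample so that the points
$$\mathbf y=(y_1,\dots,y_m),\qquad y_j=y(\alpha_j),$$
eventually avoid each subvariety of dimension less than $(\kappa+\eta)m$. A subsequence is then generic in a variety $Y$ with
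$$\dim Y\ge(\kappa+\eta)m.\tag{7.3}$$

*Derivations.* Over a dense open subset of $Y$ we have $m$ universal cycles. Each maps into $V$, because a dense set of its points does. Hence $\xi\alpha_j\in T_{\alpha_j}V$ for all $\xi\in T_{\mathbf y}Y$.

Apply Proposition 5.1, with $\varepsilon=\eta/4$, to the following functions:

* the coordinates of each $\alpha_j$ and of $y_1$, with target $(\mathbb P^1,[\infty])$;
* the coordinates of $y_j-y_1$ that are not identically zero on $Y$, with target $(\mathbb P^1,[0]+[\infty])$.

Call $\xi$ *admissible* if it is an integer combination of at most $b$ elements of $\Xi$, with coefficients at most $B^{\eta/2}$ in absolute value, such that
$$\xi y_1=0\qquad\text{and}\qquad\xi\in\Lambda_p\ \text{ for all }p\mid RQ.$$
Let $E\subset T_{\mathbf y}Y$ be the span of the admissible vectors.

*The codimension of $E$ is less than $b$.* Otherwise, choose $b$ elements of $\Xi$ that are independent modulo $E$. They have at least $B^{b\eta/2}$ combinations $\xi$ with integer coefficients in $[0,B^{\eta/2}]$. By (a) and (c), each $\xi y_1$ is an integer vector of size $O(B^{r+3\eta/4})$. So $\xi y_1$ takes at most $B^{(r+1)N'}$ values. The classes of $\xi$ modulo all the $\Lambda_p$ with $p\mid RQ$ take at most $RQ\le B^{r+4}$ values. By the choice of $b$, two combinations agree in all these data. Their difference is admissible and is not in $E$, a contradiction.

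*The dimension of $E$ is at most $\kappa m$.* Let $\xi$ be admissible. The vector $\xi\alpha_j$ is integral at primes dividing $R$ by (b). It is integral at the other primes by (c), since there $e_{\mathfrak p}=1$ and $\chi_{\mathfrak p}=0$. Thus $\xi\alpha_j\in L_{\alpha_j}$. By (a),
$$\|\xi\alpha_j\|\le bB^{1+3\eta/4}\le B^{1+\eta}.$$

If $p\mid Q$ and $\varphi$ is a coordinate of $y_j-y_1$, then (b) gives $|\xi\varphi|_p\le|\varphi|_p\le1/p$. Since $\xi y_1=0$, we get $\xi y_j\equiv0\pmod p$. By (7.2), $Q^{-1}\xi\alpha_j$ lies in $L_{\alpha_j}$, and it has norm at most $B^{1+\eta}/Q$.

So $\xi\alpha_j$ lies in a $\mathbb Q$-space of dimension at most $\kappa$ that does not depend on $\xi$. The map $\xi\mapsto(\xi\alpha_1,\dots,\xi\alpha_m)$ is injective, so $\dim E\le\kappa m$.

We conclude that $\dim Y<\kappa m+b<(\kappa+\eta)m$. This contradicts (7.3). ∎

**Proof of Theorem B.** Fix $0<\eta<1$. By Northcott's theorem we may assume that $B$ is large. Put $J=\lceil(r+1)/\eta\rceil$, and fix $J+\lceil r^2/\eta\rceil$ primes in $[B^\eta,2B^\eta]$. At least $J$ of them are good for any given $\alpha\in\Sigma$.

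Let $s_1(\alpha)\le\dots\le s_\rho(\alpha)$ be the successive minima of the $\mathbb Z$-lattice $L_\alpha$, where $\rho\le rN$. By the geometry of numbers,
$$n_\alpha(B)\asymp\prod_l\max(1,B/s_l(\alpha)),\tag{7.4}$$
with constants depending only on the rank.

Split $\Sigma$ into $O(1)$ parts and consider one of them. We may thus assume that the same primes $q_1,\dots,q_J$ are good for all $\alpha$, and that the numbers
$$\kappa_j=\#\{l:s_l(\alpha)\le B^{1+\eta}/(q_1\cdots q_{j-1})\}\qquad(1\le j\le J)$$
do not depend on $\alpha$.

We have $B^{r+1}\le q_1\cdots q_J\le B^{r+3}$, so $y(\alpha)$ is determined by its class modulo $q_1\cdots q_J$. By Lemma 7.1, the part of $y(\Sigma)$ in any one class modulo $q_1\cdots q_{j-1}$ meets at most $q_j^{\kappa_j+\eta}$ classes modulo $q_j$. Hence
$$\#\Sigma\le rB^{(r+3)\eta}\prod_jq_j^{\kappa_j}.$$

Fix $\alpha\in\Sigma$. For each $l$, the indices $j$ with $\kappa_j\ge l$ form an initial segment. By the definition of $\kappa_j$, the product of the $q_j$ over this segment is at most $\max(1,2B^{1+2\eta}/s_l(\alpha))$. Multiplying over $l$ and using (7.4), we obtain
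$$\#\Sigma\ll B^{(r+3+2rN)\eta}\,n_\alpha(B).$$
Take $\eta$ small. ∎

## 8. Rational points of bounded height

**Proof that (F) implies (BM).** We may assume that $X\subset\mathbb P^N_k$ is geometrically integral, of dimension $n$. Put $r=[k:\mathbb Q]$, $A=\mathcal O(1)$ and $\mathsf H=\exp h_A$. Each $x\in X(k)$ has a coordinate vector $\hat x\in\mathcal O_k^{N+1}$ with $\|\hat x\|\ll\mathsf H(x)$.

Let $\hat X$ be the affine cone over $X$, and put $L_x=T_{\hat x}\hat X\cap\mathcal O_k^{N+1}$. This lattice has rank $\rho=r(n+1)$ over $\mathbb Z$. Let $s_1\le\dots\le s_\rho$ be its successive minima.

The spaces $T_{\hat x}\hat X$ are the fibres of a subbundle $\mathcal E\subset\mathcal O_X^{N+1}$, which fits into
$$0\to\mathcal O(-1)\to\mathcal E\to T_X(-1)\to0 .$$
Thus $\det\mathcal E^{-1}=\mathcal O(K_X+(n+1)A)$. The covolume of $L_x$ is comparable to the height over $k$ of the subspace $T_{\hat x}\hat X$ [Sc]. So Minkowski's second theorem gives
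$$s_1\cdots s_\rho\asymp\mathsf H(x)^\rho/H_{-K_X}(x).\tag{8.1}$$

We claim that general $x$ satisfy
$$s_\rho\ll\mathsf H(x)^{1+\varepsilon}.\tag{8.2}$$
Otherwise $s_\rho/\mathsf H(x)^{1+\varepsilon}\to\infty$ along a generic sequence. Expand $\hat x$ in an integral basis of $k$ to get a point $y\in\mathbb Z^{r(N+1)}$. Pass to a subsequence that is generic in a variety $Y$ over $\mathbb Q$.

Apply Proposition 5.1 to the coordinates of $y$, with target $(\mathbb P^1,[\infty])$. It shows that $T_yY$ is spanned by integer vectors $\xi$ of size $\ll\mathsf H(x)^{1+\varepsilon}$. The natural map $Y_k\to\hat X\dashrightarrow X$ is dominant, and so is smooth at almost all points of the sequence. Hence $\hat x$ and the vectors $\xi\hat x\in L_x$ span $T_{\hat x}\hat X$ over $k$. Multiplying them by an integral basis of $k$ gives $s_\rho\ll\mathsf H(x)^{1+\varepsilon}$, a contradiction.

Let $U$ be a dense open set on which (8.2) holds. Write $k=\mathbb Q(\theta)$ with $\theta$ integral. Using $\theta$ as an extra coordinate, regard $\hat X$ as a closed subscheme $V\subset\mathbb A_{\mathbb Q}^{N+2}$. The point $\alpha=(\theta,\hat x)$ has residue field $k$, and $L_\alpha=L_x$.

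For $x\in U(k)$ with $B/2<\mathsf H(x)\le B$ and any fixed $c$, formulas (7.4), (8.1) and (8.2) give
$$n_\alpha(cB)\ll B^{\rho\varepsilon}\prod_l(B/s_l)\ll B^{\rho\varepsilon}H_{-K_X}(x).$$
Apply Theorem B with $R=|\operatorname{disc}k|$ and box size $cB$, for a large constant $c$. Uniformly in $B\ge1$ and $T>0$, we get
$$\#\{x\in U(k):B/2<\mathsf H(x)\le B,\ H_{-K_X}(x)\le T\}\ll B^{(\rho+1)\varepsilon}\,T.$$

For each $B$, the values of $H_{-K_X}$ lie in $O(\log 2B)$ dyadic intervals. Summing over dyadic $T$ and $B$ gives
$$\sum_{x\in U(k)}H_{-K_X}(x)^{-1}\,\mathsf H(x)^{-(\rho+2)\varepsilon}<\infty .$$
If $K_X+L$ is big, Kodaira's lemma gives $H_L\gg H_{-K_X}\mathsf H^\delta$ on a dense open set, for some $\delta>0$. Taking $(\rho+2)\varepsilon\le\delta$ proves (BM). ∎

**Proof of Theorem A.** We have shown that (V0) implies (F), and that (F) implies both (V2) and (BM). Statement (V2) implies (V1), because $N^{(1)}(D,x)\le h_D(x)-m_S(D,x)+O(1)$. Statement (V0) is a special case of (V1). Finally, apply (BM) with $L=-K_Y+\varepsilon A$ and $\varepsilon$ rational. The terms of a convergent series are bounded, which gives (V0). ∎

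**Proof of Corollary C.** For part 1, apply (BM) to $tL$, with $t$ rational and $a(X,L)<t<a(X,L)+\varepsilon$. If $t>0$, then $N(U,L,B)\le B^t\sum_{x\in U(k)} H_L(x)^{-t}$. If $t\le0$, then $U(k)$ is finite, and we remove it from $U$.

For part 2, put $L=-K_X$, so that $a(X,L)=1$. Hacon and Jiang [HJ] proved that, for $X$ smooth, projective and uniruled and $L$ big and semiample, the subvarieties $Y$ with $a(Y,L)>a(X,L)$ lie in a proper closed subset. Here $a(Y,L)$ is computed on a resolution. Let $U$ be the complement of this subset and its Galois conjugates.

If a geometrically integral subvariety $Y$ meets $U$, apply (BM) to $(1+\varepsilon)L$ on a resolution of $Y$. This gives the bound $O(B^{1+\varepsilon})$ outside a proper closed subset of $Y$. A subvariety that is not geometrically integral has no dense set of $k$-points. Induction on dimension now gives $N(Y\cap U,L,B)\ll B^{1+\varepsilon}$ for every subvariety $Y$, including $X$. ∎

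## 9. Number fields and class groups

**Proof of Corollary D.** (1) We may assume that $D$ is large. Let $F\subset\overline{\mathbb Q}$ have degree $r$ and discriminant $\pm D$. The successive minima of $\mathcal O_F$ are at least $1$, and their product is $\asymp D^{1/2}$. By (7.4),
$$\#\{\alpha\in\mathcal O_F:\|\alpha\|\le D\}\asymp D^{r-1/2}.$$
The field $F$ has $O_r(1)$ proper subfields, and each contains $O(D^{r/2})$ of these integers. So $\gg D^{r-1/2}$ of them generate $F$.

Let $\nu$ be the number of such fields, and let $\Sigma$ be the set of all these generators. Apply Theorem B with $V=\mathbb A^1$ and $B=R=D$. Here $L_\alpha=\mathcal O_{\mathbb Q(\alpha)}$, so
$$\nu\,D^{r-1/2}\ll\#\Sigma\ll D^\varepsilon D^{r-1/2}.$$

(2) By tame ramification, every prime $p>r$ dividing the norm of the relative discriminant divides it to order at least $\iota$. The exponents of the primes $p\le r$ are bounded. There are $O(B^{1/\iota})$ such integers up to $B$. Each determines the absolute discriminant up to sign, so part 1 applies in degree $r[k:\mathbb Q]$.

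(3) By class field theory, $F$ has $(\#\mathrm{Cl}(F)[\ell]-1)/(\ell-1)$ everywhere unramified cyclic extensions of degree $\ell$. Each has degree $r\ell$ over $\mathbb Q$ and discriminant $\pm|\operatorname{disc}F|^\ell$. Apply part 1. ∎
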